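\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[linktocpage]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\def\cx{\mathbb C} \def\R{\mathbb R} \def\Z{\mathbb Z} \def\P{\mathbb P}
\def\bA{\mathbb A} \def\bB{\mathbb B} \def\bI{\mathbb I}
\def\cC{\mathcal C} \def\cP{\mathcal P} \def\cT{\mathcal T} \def\cH{\mathcal H}
\def\cD{\mathcal D} \def\cV{\mathcal V} \def\O{\mathcal O}
\def\ff{\mathfrak f} \def\fm{\mathfrak m} \def\bt{\mathbf t} \def\ii{\mathrm i}
\def\ep{\varepsilon} \def\De{\Delta} \def\La{\Lambda}
\def\tw{\mathrm{tw}} \def\loc{\mathrm{loc}}
\def\ov{\overline} \def\wh{\widehat} \def\wt{\widetilde}
\def\lb{\langle\!\langle} \def\rb{\rangle\!\rangle}

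\title[The extended holomorphic anomaly equation]{The extended holomorphic anomaly equation for the real Gromov-Witten invariants of the quintic and the bicubic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Walcher conjectured that the real Gromov-Witten invariants of a Calabi-Yau 3-fold satisfy an extension of the holomorphic anomaly equation. We prove this in all genera for his two compact examples, the quintic and the bicubic. The 3-fold is realized as a fixed component of a circle action on a Real 5-fold, whose invariants are then split along conjugate pairs of nodes.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The holomorphic anomaly equation of \cite{BCOV} predicts that each higher genus Gromov-Witten potential of a Calabi-Yau 3-fold is determined by the lower genus ones up to a rational function. For the complex invariants of the quintic this is the subject of \cite{CGL1, CGL2, GJR}. Walcher \cite{W1, W2} conjectured an extended equation for the real invariants, which were later constructed in all genera by Georgieva and Zinger \cite{GZ1}.

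The genus zero prediction was proved for the quintic in \cite{PSW}. In genus one, Popa and Zinger \cite{PZ} proved Walcher's annulus and Klein bottle formulas; see also \cite{GZ2}. The solutions of the extended equation are described by Feynman rules \cite{COY, KoM, AL}, and Espreafico \cite{E} has recently used the equation to predict further invariants. To our knowledge, it has not been proved for the real invariants of a compact Calabi-Yau 3-fold in any genus $g\ge2$. In this article we prove it in all genera for the quintic and the bicubic.

\medskip
Throughout, $X\subset\P^m$ is a smooth 3-fold cut out by real equations of degrees $2k_i+1$, where either $m=4$ and $(k_i)=(2)$, or $m=5$ and $(k_i)=(1,1)$. Let $H$ be the hyperplane class and $e(X)$ the Euler characteristic. In the two cases
\[
(\nu,\mu,c,e(X))=(5,\,5^5,\,\tfrac25,\,-200),\qquad (9,\,3^6,\,\tfrac49,\,-144).
\]
Let $F_g(T)$ be the complex genus $g$ potential of $X$, including its degree zero terms. Let $N_{g,d}$ be the real invariant for connected domains of genus $g$ and degree $d$. We use orientation data induced from $\P^m$, cf. \S\ref{S.orW}. Our convention, fixed in \S\ref{S.or}, differs from that of \cite{GZ1} at most by a sign depending only on $g$. With $\ii=\sqrt{-1}$, the \textsf{total amplitudes} are
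\begin{equation}\label{G}
G_\chi(T)=\Big(\frac{\ii}{\sqrt2}\Big)^{\chi}\sum_{d\ge1}N_{\chi+1,d}\,e^{dT/2}+2^{-\chi/2-1}F_{\chi/2+1}(T),\qquad \chi\ge-2,
\end{equation}
cf. \cite[(2.11)]{W2}. The last term is present only for even $\chi$, and $G_{-2}=F_0$.

Set $D=q\,d/dq$ and
\[
I(q;\ep)=\sum_{d\ge0}q^{d+\ep}\,\frac{\prod_i\prod_{j=1}^{(2k_i+1)d}((2k_i+1)\ep+j)}{\prod_{j=1}^d(\ep+j)^{m+1}}=I_0+I_1\ep+I_2\ep^2+I_3\ep^3 \mod \ep^4,
\]
\[
T=\frac{I_1}{I_0},\quad A=\frac{D^2T}{DT},\quad B_j=\frac{D^jI_0}{I_0},\quad B=B_1,\quad Y=\frac1{1-\mu q},\quad C=\nu Y.
\]
For $\chi+n>0$, the \textsf{vertex} $\cP_{\chi,n}$ is the $n$-th derivative at $(\xi^0,\xi^1)=(I_0,I_1)$ of
\begin{equation}\label{Ghat}
\wh G_\chi(\xi^0,\xi^1)=(\xi^0)^{-\chi}\,G_\chi(\xi^1/\xi^0)-\delta_{\chi,0}\,\tfrac{e(X)}{48}\log\xi^0 .
\end{equation}
It is a symmetric $n$-linear form, which we evaluate on the vectors
\[
e_0=-(I_0,I_1),\qquad e_1=(0,I_0\,DT),\qquad e'=e_1-Be_0=(DI_0,DI_1).
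\]
We write $P_{\chi,n}=\cP_{\chi,n}(e_1,\dots,e_1)=I_0^{-\chi}(DT)^n\,G_\chi^{(n)}(T)$. The \textsf{propagator} $S=\sum S^{ab}e_a\otimes e_b$ and the \textsf{terminator} $\De=\sum\De^ae_a$ are the usual ones, cf. \cite{YY, CGL2, W1}:
\begin{gather*}
S^{11}=\frac{A+2B}{C},\quad S^{01}=S^{10}=-\frac{B_2}{C},\quad S^{00}=\frac{-B_3+(B+Y-1)B_2+c(Y-1)B}{C},\\
\De^1=-P_{-1,2}/C,\qquad \De^0=(D+A+B)\De^1 .
\end{gather*}
Denote by $\ff=\cP^{S,\De}$ the sum over connected Feynman graphs built from these data, cf. \S\ref{S.feyn}. Our main result is the following.

\begin{theorem}[Real Feynman Rule]\label{T.main}
Let $X$ be a smooth real quintic or bicubic. Whenever $\chi+n>0$,
\[
f_{\chi,n}:=\ff_{\chi,n}(e',\dots,e')\ \in\ R:=\cx[q^{1/2},Y].
\]
Moreover, there is an absolute constant $M$ such that for $l=M(\chi+n)$ the series $(1-\mu q)^lf_{\chi,n}$ is a polynomial in $q^{1/2}$ of degree at most $3l$.
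\end{theorem}

For $\chi\ge1$, the function $f_{\chi,0}$ is the sum of $I_0^{-\chi}G_\chi$ and an explicit expression in the lower amplitudes. Thus in each genus all the real invariants are determined by the complex invariants, the real invariants of lower genus, and $O(g)$ numbers. For instance, the genus two invariants satisfy
\begin{equation}\label{genus2}
I_0^{-1}G_1=f_{1,0}-\De^1P_{0,1}-\tfrac{e(X)}{48}\De^0+\tfrac13C(\De^1)^3 .
\end{equation}
In general, the inverse relation $\cP=\ff^{-S,-\De}$ writes each $P_{\chi,n}$ as a polynomial over $R$ in $B$, $S^{ab}$ and $\De^a$. These polynomials satisfy Walcher's equation, in the form given to it in \cite{AL}.

\begin{cor}[Extended Holomorphic Anomaly Equation]\label{C.hae}
For all $\chi\ge1$,
\begin{gather*}
\frac{\partial P_{\chi,0}}{\partial S^{11}}=-\frac12P_{\chi-2,2}-\frac12\sum_{\substack{\chi_1+\chi_2=\chi-2\\ \chi_1,\chi_2\ge0}}P_{\chi_1,1}P_{\chi_2,1},\qquad
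\frac{\partial P_{\chi,0}}{\partial\De^1}=-P_{\chi-1,1},\\
\Big(\frac{\partial}{\partial B}-S^{11}\frac{\partial}{\partial S^{01}}-2S^{01}\frac{\partial}{\partial S^{00}}-\De^1\frac{\partial}{\partial\De^0}\Big)P_{\chi,0}=0 .
\end{gather*}
\end{cor}

Our bound on the holomorphic ambiguity $f_{\chi,0}$ is weaker than the one assumed in \cite{E}. We do not prove the conifold gap condition, and we do not determine the ambiguities.

\medskip
The proof starts from the idea behind the splitting formula of Georgieva and Ionel \cite{GI2}: along a {\em conjugate pair} of nodes a real moduli space factors like a complex one, and the orientation signs cancel. They obtain such nodes by degenerating a target curve. We obtain them from a circle action on a Real 5-fold $W$, whose fixed locus is the disjoint union of $X$ and another submanifold $O$. The normal bundle of $X$ has the form $N\oplus\phi^*\ov N$, as in the local theory of \cite{GI1, GI2}.

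\begin{theorem}[Splitting Theorem]\label{T.split}
The equivariant real correlators $\cC$ of $W$ are a Feynman transform of the twisted real correlators of its fixed locus:
\[
\cC=(\cC^X\oplus\cC^O)^{\Pi,\Xi}.
\]
The part of the propagator $\Pi$ which joins $X$ to $O$ is given by \eqref{mixed}, in terms of the complex genus zero theory of $W$.
\end{theorem}

We now outline how Theorem~\ref{T.main} follows. Since $W$ is compact, its invariants are polynomials in the equivariant parameter $t$. The mirror variable of $X$ turns out to be $q=(\text{Novikov monomial})/p^2$, where $p$ is a translate of $t$. We show that the mixed part of $\Pi$ has poles only at $t=0$, $p=0$ and $\mu q=1$. Removing it decouples $X$ from $O$, so that some Feynman transform of $\cP$ has only these poles. This forces it to be rational in $q^{1/2}$, once its propagator and terminator are normalized. Neither $\Xi$ nor the invariants of $O$ are ever computed.

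The use of a master space and of polynomiality in $t$ comes from the complex theory \cite{FL, CGL1, CGL2}. The resummation of localization graphs is due to Givental \cite{G2}, see also \cite{CGT, CI}, and the isolation of one summand of a quantum connection is in the spirit of \cite{Ir}.

\medskip
\noindent{\bf Outline of paper.} Section~\ref{S.back} reviews Feynman transforms and real moduli spaces. Section~\ref{S.or} treats orientations, and Section~\ref{S.W} constructs $W$. Theorem~\ref{T.split} is proved in Section~\ref{S.split}. The contribution of $X$ is analyzed in Section~\ref{S.X}, and Theorem~\ref{T.main} and its corollary are proved in Section~\ref{S.main}.

\section{Background and notation}\label{S.back}

\subsection{Feynman transforms}\label{S.feyn}
Let $\cC=(\cC_{\chi,n})$ be a collection of symmetric $n$-linear forms on a module $E$, indexed by $\chi\ge-2$ and $n\ge0$ with $\chi+n>0$. Let $S\in E\otimes E$ be symmetric and let $\De\in E$. Consider connected graphs with $n$ ordered legs and any number of unordered tails. Each vertex $v$ has a valence $n_v$ and a label $\chi_v\ge-2$, subject to
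\[
\chi_v+n_v>0,\qquad \chi=\textstyle\sum_v\chi_v+2\,\#\text{edges}+\#\text{tails}.
\]
The \textsf{Feynman transform} $\cC^{S,\De}_{\chi,n}$ is the sum over these graphs, weighted by $1/|\mathrm{Aut}|$, of the contraction of $\bigotimes_v\cC_{\chi_v,n_v}$ with $S$ on each edge and $\De$ on each tail. We have
\begin{equation}\label{count}
\textstyle\sum_v(\chi_v+n_v)=\chi+n,\qquad \sum_vn_v\le3(\chi+n),
\end{equation}
so the sum is finite. On the series $\exp\sum\lambda^\chi\cC_{\chi,n}(a,\dots,a)/n!$ the transform acts by $\exp(\frac12\lambda^2\partial_S+\lambda\partial_\De)$. Therefore
\begin{equation}\label{group}
(\cC^{S,\De})^{S',\De'}=\cC^{S+S',\De+\De'} .
\end{equation}

\subsection{The lowest order terms}
Write $\wh F=\wh G_{-2}$. The mirror theorem \cite{G1} states that $\nu I_2=\partial_1\wh F$ and $\nu I_3=-\partial_0\wh F$ at $(I_0,I_1)$. We thus regard $I$ as a point of the graph of $d\wh F$, which is a Lagrangian cone for the form $\Omega(a,b)=\sum_j(a^jb_j-b^ja_j)$. For $\ep=H/z$,
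\begin{equation}\label{pair}
\textstyle\int_Xa(-\ep)\,b(\ep)=-z^{-3}\,\Omega(a,b).
\end{equation}
The Picard-Fuchs equation is $D^4I=(Y-1)(2D^3+(1+c)D^2+cD+c')I$, where $c'$ is a constant. Put $\Omega_{ij}=\Omega(D^iI,D^jI)$. Since the graph is a Lagrangian cone, $\Omega_{01}=\Omega_{02}=0$. Differentiating and using $DY=Y(Y-1)$ gives
\begin{equation}\label{omega}
P_{-2,3}=\Omega_{12}=-\Omega_{03}=C,\qquad \Omega_{13}=(Y-1)C,\qquad\Omega_{23}=-c(Y-1)C.
\end{equation}
In particular, each $\Omega_{ij}$ is a polynomial in $Y$ of degree at most $i+j$.

\begin{lemma}\label{L.low}
The forms $\ff=\cP^{S,\De}$ have the following properties.
\begin{enumerate}
\item[(a)] $\ff_{\chi,n+1}(e_0,\cdot)=(\chi+n)\,\ff_{\chi,n}$ if $\chi+n>0$, and $\ff_{-2,3}(e_0,\cdot)=0$.
\item[(b)] $\ff_{-2,n}$ takes values in $R$ on the basis $(e_0,e')$, and $f_{-2,3}=C$.
\item[(c)] $\ff_{-1,2}=\ff_{-1,3}=0$.
\end{enumerate}
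\end{lemma}

\begin{proof}
(a) By the homogeneity of \eqref{Ghat}, the same identities hold for $\cP$, and $\cP_{-1,2}(e_0,\cdot)=0$. Sum over the position of the leg $e_0$ and use \eqref{count}.

(b) For a vector $a=(a^j,a_j)$, let $\xi(a)=(a^0,a^1)$, let $\pi(a)$ be the covector with components $a_j-\sum_k\wh F_{jk}a^k$, and let $\xi'(a)=\xi(a)-S\pi(a)$. Then $\pi(I)=\pi(DI)=0$ and
\[
\Omega(a,b)=\pi(b)(\xi'(a))-\pi(a)(\xi'(b)).
\]
In the basis $(e_1,e_0)$ and its dual, $I_1=TI_0$ and \eqref{omega} give
\begin{align*}
\xi(D^2I)&=(A+2B,\,-B_2), & \pi(D^2I)&=(C,\,0),\\
\xi(D^3I)&=(*,\,-B_3), & \pi(D^3I)&=((B+Y-1)C,\,C).
\end{align*}
Hence $\xi'(D^2I)=0$ and $\xi'(D^3I)=c(Y-1)e'$, where the $e_1$-component is read from $\Omega_{23}$. By the Picard-Fuchs equation, all $\xi'(D^jI)$ and $\pi(D^jI)$ then have coordinates in $R$ with respect to $(e_0,e')$.

Let $\Psi$ and $\Psi'$ be the generating functions of the $\cP_{-2,n}$ and of the $\ff_{-2,n}$. Summing over trees gives $d\Psi'(\xi-S\,d\Psi(\xi))=d\Psi(\xi)$. So the graph of $d\Psi'$ is parametrized by $(\xi',\pi)$ applied to $(1+y)I(qe^x)-I(q)$. This is a power series in $x,y$ over $R$, and its $\xi'$-component has linear part $xe'-ye_0$. Inverting that component proves (b).

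(c) We have $\ff_{-1,2}(e_0,\cdot)=0$ and $\ff_{-1,2}(e_1,e_1)=P_{-1,2}+\De^1C=0$. By (a), it remains to compute $\ff_{-1,3}(e_1,e_1,e_1)=P_{-1,3}+\De^1P_{-2,4}+\De^0C$. This vanishes because $P_{\chi,n+1}=(D+\chi B-nA)P_{\chi,n}$.
\end{proof}

\begin{lemma}\label{L.rigid}
Let $\La$ be a ring containing $\cx[[q^{1/2}]]$ and let $R\subset\bB\subset\La$ be a subring. Suppose that $S'$ and $\De'$ are defined over $\La$ and that $\ff'=\ff^{S',\De'}$ takes values in $\bB$ on $(e',\dots,e')$ for
\[
(\chi,n)=(-2,4),\ (-2,5),\ (-2,6),\ (-1,2),\ (-1,3).
\]
Then the components of $S'$ and $\De'$ in the basis $(e_0,e')$ lie in $\bB$. They are fixed polynomials over $R$ in these five values.
\end{lemma}

\begin{proof}
Let the indices $0,1$ refer to $e_0,e'$. By Lemma~\ref{L.low}, a vertex $\ff_{-2,3}$ vanishes on $e_0$, while $\ff_{-2,4}(e_0,e',e',e')=C$, and the vertices $\ff_{-1,2}$ and $\ff_{-1,3}$ vanish. The five values are therefore
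\[
3C^2S'^{11},\quad 10C^2S'^{01},\quad 10C^2S'^{00},\quad C\De'^1,\quad C\De'^0,
\]
each up to a polynomial over $R$ in the components which precede it in this list. Since $C$ is a unit of $R$, we can solve successively.
\end{proof}

\subsection{Real moduli spaces}\label{S.vfc}
A \textsf{symmetric curve} $(\Sigma,\sigma)$ is a nodal curve with an anti-holomorphic involution. If $\Sigma/\sigma$ is connected, then $\Sigma$ is either connected or a \textsf{doublet}, that is, two halves interchanged by $\sigma$. We set $\chi=-\chi(\O_\Sigma)$. This equals $g-1$ for a connected curve of genus $g$, and $2g-2$ for a doublet with halves of genus $g$.

Let $W$ be a projective manifold of odd complex dimension $2r+1$ with a real structure $\phi$. We consider the moduli spaces of stable real maps $f:\Sigma\to W$ with $\Sigma/\sigma$ connected and $n$ ordered pairs $(y_i^+,y_i^-)$ of conjugate marked points. Evaluation maps and $\psi$-classes are taken at $y_i^+$. We use the following standard properties of virtual classes, as they are used for real maps in \cite{GZ1, GZ2, GZ3}.
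\begin{enumerate}
\item[(V1)] An orientation of the virtual tangent bundle determines a virtual class. In class $\beta$ its real dimension is $c_1(W)\cdot\beta-(2r-2)\chi+2n$. It is compatible with forgetting marked pairs, so the divisor and dilaton equations hold.
\item[(V2)] Up to the comparison of orientations, the class of a stratum with a conjugate pair of nodes is obtained from that of the normalizations by inserting the diagonal of $W$. The class for a disjoint union of domains is the product.
\item[(V3)] If a circle acts holomorphically on $W$ and commutes with $\phi$, these classes are equivariant and the virtual localization formula \cite{GP, Hi} holds.
\end{enumerate}

\section{Orientations}\label{S.or}

We need orientations for which all ways of attaching conjugate nodes have the same sign. For target curves this is the main point of \cite[\S7]{GI2}. We give a direct argument, which also fixes our convention.

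Over the stack of symmetric curves consider the line
\[
\delta_\Sigma=\det(\mathrm{Def}\,\Sigma-\mathrm{Aut}\,\Sigma)^\R\otimes\det H^\bullet(\Sigma,\O)^\R,
\]
the determinant of a virtual space of even dimension. It is orientable by \cite[Theorem 1.3 and (3.1)]{GZ1}. Let $\wt\Sigma$ be the normalization of $\Sigma$ at a conjugate pair of nodes $y^\pm$, and let $y_1,y_2$ lie over $y^+$. Then $\delta_\Sigma$ and $\delta_{\wt\Sigma}$ differ by the four complex lines
\[
T_{y_1},\quad T_{y_2},\quad T_{y_1}\otimes T_{y_2},\quad \O_{y^+}.
\]
Their complex orientations identify the orientations of $\delta_\Sigma$ with those of $\delta_{\wt\Sigma}$. Since four is even, this does not depend on which node is called $y^+$. The identifications at different pairs of nodes commute. On a doublet, $\delta$ has a complex orientation. It is the same for both halves, because the complex rank $2g-2$ is even.

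\begin{lemma}\label{L.delta}
The lines $\delta$ can be oriented so that the orientations are multiplicative under disjoint unions, complex on doublets, and preserved by attaching a conjugate pair of nodes.
\end{lemma}

\begin{proof}
The stack of connected symmetric curves of genus $g$, with any number of conjugate marked pairs, is connected. Indeed, each real circle can be shrunk to a node and removed, and smooth curves without real points form a connected family. So it suffices to choose one orientation $o_g$ for each $g$, and the sign of each attaching operation can be computed on any one curve. The operations are:
\begin{enumerate}
\item[(1)] those which produce a doublet;
\item[(2)] joining a doublet to a connected curve;
\item[(3)] joining a connected curve to itself;
\item[(4)] joining the two halves of a doublet;
\item[(5)] joining two connected curves.
\end{enumerate}
Choose $o_0$ arbitrarily. Define $o_1$ by applying (4) to a rational doublet, and $o_{g+2}$ by applying (2) to $o_g$ and a genus one doublet.

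\smallskip
\textsc{Step 1.} Operation (1) is complex linear, so it preserves orientations. For (2), degenerate a doublet of positive genus to a chain of genus one doublets. If the doublet is rational, attach a genus one doublet to it and perform the two operations in the other order. For (3), let $y_1$ and $y_2$ collide on a rational bubble, which reduces to (1) and (2). For (4), degenerate the doublet to a rational one carrying $y_1,y_2$, with a second doublet attached, and use (2).

For (5), a curve of odd genus degenerates to one obtained by (4). Changing the order of the operations then reduces to (2) and (3). If both genera are even, (2) reduces us to two curves of genus zero.

\smallskip
\textsc{Step 2.} It remains to compare (5) for two rational curves with (4) for a rational doublet. These give the two ends of the family $\cx/(\Z+\ii\tau\Z)$, $0<\tau<\infty$, with $\sigma(z)=\ov z+\frac12$. Over the compactified family the inverse dualizing sheaf is trivialized by a real vector field $\zeta$. Its cohomology differs from the tangent complex of the stack only by complex lines at the nodes. So multiplication by $\zeta$ orients $\delta$ along the whole family.

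At either end, the normalization sequences carry this orientation to the one given by
\[
\zeta:H^0(\wt\Sigma,\O)^\R\ \xrightarrow{\ \cong\ }\ \mathrm{aut}(\wt\Sigma;y_1^\pm,y_2^\pm)^\R .
\]
If $\wt\Sigma$ is a doublet, this map is complex linear with respect to one half. Exactly one of $y_1,y_2$ lies on the other half, so (4) gives the opposite orientation. If $\wt\Sigma$ consists of two rational curves, identify both with $(\P^1,-1/\ov z)$ so that $y_j=0$. The residues of $\zeta^{-1}$ at $y_1$ and $y_2$ are opposite, so $\zeta$ restricts to opposite vector fields on the two copies. Thus $o_0\cdot o_0$ also gives the opposite orientation, and the two signs cancel.
\end{proof}

For a complex bundle $E\to W$, let $E^\tw=E\oplus\phi^*\ov E$ with the real structure swapping the summands. Over a real map, its real index is identified with the index of $\ov\partial_E$, and so has a complex orientation. A \textsf{twisted orientation} on $W$ \cite[Definition 7.1]{GI2} consists of a complex line bundle $L$, a homotopy class of Real trivializations of the determinant of $TW\oplus(L^\vee)^\tw$, and a compatible spin structure on the real part of this bundle. As recalled in \cite[\S7]{GI2}, for each real map $f$ there is a unique homotopy class of Real isomorphisms
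\begin{equation}\label{triv}
f^*(TW\oplus(L^\vee)^\tw)\cong\cx^{2r+3}=\cx\oplus(\cx^{r+1})^\tw
\end{equation}
compatible with these data. We orient the moduli spaces using \eqref{triv}, Lemma~\ref{L.delta}, and the complex orientations of the two twisted summands and of the lines $T_{y_i^+}$.

\begin{prop}\label{P.or}
These orientations are multiplicative under disjoint unions. Attaching a conjugate pair of nodes has sign $(-1)^r$. For a doublet $\Sigma_1\sqcup\Sigma_2$ of genus $g$, the orientation differs from the complex one determined by $\Sigma_1$ by
\[
(-1)^{r(g-1)+c_1(L)\cdot f_*[\Sigma_2]},
\]
with a further factor $-1$ for each $y_i^+$ on $\Sigma_2$.
\end{prop}

\begin{proof}
All the factors have even dimension, which gives the first claim. The isomorphism \eqref{triv} pulls back to the corresponding one on a normalization, and it is complex linear over a node and over a half. By Lemma~\ref{L.delta}, only the twisted summands contribute signs.

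As in \cite[Lemma 7.5]{GI2}, the real fiber of $E^\tw$ over $y^\pm$ is identified with $E_{y^+}\oplus E_{y^-}$ by projection, and with $E_{y^+}\oplus\ov E_{y^-}$ by restriction to $y^+$. The discrepancy is $(-1)^{\mathrm{rk}\,E}$, and the total rank is $r+2$. On a doublet the same comparison gives $(-1)^{\chi(\Sigma_2,E)}$. Apply this to $E=L^\vee$ and $E=\cx^{r+1}$.
\end{proof}

\section{The master space}\label{S.W}

\subsection{Construction}
Let $V\to\P^m$ be the toric bundle whose fiber is the del Pezzo surface of degree six, with homogeneous coordinates and rays
\[
\begin{array}{cccccc}
u_+&u_-&v_+&w_+&w_-&v_-\\
(1,0)&(0,1)&(-1,1)&(-1,0)&(0,-1)&(1,-1)
\end{array}
\]
and with $u_\pm$ twisted by $\O(1)$. The real structure $\phi$ conjugates all coordinates and interchanges $+$ with $-$. The circle acts with weights $\pm1$ on $u_\pm$ and commutes with $\phi$. We use the same letters for the equivariant divisor classes, so that
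\begin{equation}\label{div}
u_\pm=H\pm t+w_\pm\pm(v_+-v_-).
\end{equation}
Let $\Phi_{i0}$ be the equations of $X$. Choose general real forms $\Phi_{ij}$ on $\P^m$ of degree $2(k_i-j)+1$ for $1\le j\le k_i$. Define $W\subset V$ by
\begin{equation}\label{W}
\sum_{j=0}^{k_i}\Phi_{ij}\cdot(u_+u_-)^j(w_+w_-)^{k_i-j}=0\qquad\text{for all }i.
\end{equation}
These equations are real and invariant. Their classes $W_i=(2k_i+1)H+k_i(w_++w_-)$ are base point free, since $u_+u_-$ and $w_+w_-$ have no common zero.

Let $\cH$ be the even equivariant cohomology of $W$ with complex coefficients. It is a free $\cx[t]$-module with a perfect pairing, and we fix dual bases $\varphi_\alpha,\varphi^\alpha$. A class in $\cH[t^{-1}]$ is \textsf{ambient} if it is restricted from $V$.

\begin{lemma}\label{L.W}
$W$ is a smooth 5-fold. Its fixed locus is $X\sqcup O$, where $O$ has no odd cohomology. The normal bundle of $X$ is $N^\tw$, where $N=\O(1)$ has weight $t$. The pairing is nondegenerate on the ambient classes, and the even classes orthogonal to them vanish on $X$.
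\end{lemma}

\begin{proof}
The map $(u_+u_-:w_+w_-)$ sends $V$ to $Z=\P(\O\oplus\O(2))$, and $W$ is the preimage of a complete intersection $K\subset Z$ of ample divisors. The 4-fold $K$ meets the two coordinate sections of $Z$ transversally, in $X$ and in a linear $\P^3$. It is smooth elsewhere by Bertini's theorem. The map $V\to Z$ is a submersion away from $\{u_+=u_-=0\}$ and $\{w_+=w_-=0\}$, and it maps these isomorphically onto the two sections. Hence $W$ is smooth.

The fixed locus of $V$ consists of these two loci and the divisors $\{v_\pm=0\}\cong Z$. Therefore $O=\P^3\sqcup K\sqcup K$, and $u_\pm$ are normal coordinates to $X$. By the Lefschetz theorems, $K$ has no odd cohomology and the pairing is nondegenerate on the image of $H^*(Z)$. The even cohomology of $X$ and of $\P^3$ is ambient. The last claim now follows from the localization theorem.
\end{proof}

\subsection{Orienting $W$}\label{S.orW}
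The virtual Real bundle $T\P^m-\bigoplus\O(2k_i+1)$ has trivial determinant. Its real part is stably $4\gamma$, where $\gamma$ is the tautological line over $\R\P^m$, so it is spin. A choice of twisted orientation on it with $L$ trivial restricts to $X$. There are four choices, given by a sign and a spin structure on $\R\P^m$. We use any one of them to define $N_{g,d}$.

\begin{lemma}\label{L.orW}
$W$ has a twisted orientation with $L=\O(u_++v_+-w_+)$. It can be chosen so that, for maps into $X$, the orientation determined by $W$ is the product of the one determined by $X$ and the complex orientation of the index of $\ov\partial_N$.
\end{lemma}

\begin{proof}
By the Euler sequences, $TV-\bigoplus\O(W_i)$ is stably isomorphic to
\[
\O(1)^{m+1}\oplus(\O(u_+)\oplus\O(v_+)\oplus\O(w_+))^\tw-\textstyle\bigoplus\O(W_i).
\]
Since $\sum k_i=2$, its determinant is $\det L^\tw$. The real part of $\O(w_++w_-)$ is trivial, so that of $\O(W_i)$ is $\gamma$. The second Stiefel-Whitney class of the real part is therefore $u_++v_++w_+\equiv c_1(L)\bmod 2$. So a twisted orientation exists over $V$, and it restricts to $W$.

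Along $\P^m=\{u_+=u_-=0\}$ we have $L=N$, and the bundle to be trivialized contains the extra summand $(N\oplus N^\vee)^\tw$. This has structure group $SU(2)$, and hence a canonical trivialization of its determinant and a canonical spin structure. Removing it gives one of the four choices above. All four occur, since both the sign and $w_1(\gamma)$ extend to $V$. Over a curve, $N\oplus N^\vee$ has an $SU(2)$-trivialization. It is complex linear and turns \eqref{triv} for $W$ into a stabilization of \eqref{triv} for $X$.
\end{proof}

\subsection{Correlators}
Fix an integral ample class
\[
\omega=\kappa_0H+\kappa_1(w_++w_-)+\kappa_2(v_++v_-),\qquad \kappa_j>0.
\]
After increasing $\kappa_0$ we may assume that $\kappa_0\ne2\kappa_2$. Put
\[
\bA=\cx[t][[s]]\ \subset\ \La=\cx[t^{\pm1}][[s]].
\]
For $a_i(z)\in\cH[z][[s]]$ define
\[
\langle a_1,\dots,a_n\rangle_\chi=2^{-n-\chi/2}\sum_\beta s^{\omega\cdot\beta}\int\prod_i\mathrm{ev}_i^*a_i(\psi_i)\ \in\ \bA,
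\]
where the integral is over the equivariant virtual class of real maps of class $\beta$, doublets included.

Interchanging $y_i^+$ and $y_i^-$ reverses the orientation and the sign of $\psi_i$. So this expression is invariant in each argument under the involution
\[
\iota a(z)=-\phi^*a(-z).
\]
By Proposition~\ref{P.or} with $r=2$, the genus $g$ doublets contribute $2^{-g}$ times the complex genus $g$ correlator of the $\frac12(a_i+\iota a_i)$, with Novikov variables
\begin{equation}\label{Nov}
Q^\beta=(-1)^{c_1(L)\cdot\ov\beta}s^{2\omega\cdot\beta}=(-1)^{(H+v_+)\cdot\beta}s^{2\omega\cdot\beta},\qquad\ov\beta=-\phi_*\beta .
\end{equation}
Since $Q^{\ov\beta}=(-1)^{c_1(W)\cdot\beta}Q^\beta$, the complex correlators are unchanged when $\iota$ is applied to all arguments at once.

\subsection{The base point}
Let $\fm$ be a monomial in $H,v_\pm,w_\pm$, and let $\fm_\beta$ be obtained from it by replacing each factor $E$ by $E+(E\cdot\beta)z$. Define
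\[
\bI_\fm(z)=\sum_\beta Q^\beta\,\fm_\beta\,\prod_i\prod_{j=1}^{W_i\cdot\beta}(W_i+jz)\,\prod_E\frac{\prod_{j\le0}(E+jz)}{\prod_{j\le E\cdot\beta}(E+jz)},
\]
where $E$ runs over the toric divisors of $V$ and $\beta$ over its effective classes. Write $\bI$ for $\bI_\fm$ with $\fm=1$, and let $-z+\bt(z)$ be the polynomial part of $-z\bI(-z)$ at $z=\infty$. Then $\bt\in s\,\cH[z][[s]]$. The operation $a\mapsto\phi^*a(-z)$ interchanges the terms $\beta$ and $\ov\beta$ of $\bI$, so $\iota\bt=\bt$.

Let $\lb\cdots\rb$ denote the derivatives at $\bt$ of the complex genus zero potential, and put
\[
\wh a=a(z)+\sum_\alpha\Big\langle\!\!\Big\langle a,\frac{\varphi^\alpha}{-z-\psi}\Big\rangle\!\!\Big\rangle\varphi_\alpha,\qquad \cT=\{\wh a: a\in\cH[z][[s]]\}.
\]
We use two results of the complex theory.
\begin{enumerate}
\item[(M1)] By the mirror theorem for nef complete intersections in toric manifolds \cite{G1, CG, CCIT, Co}, all $\bI_\fm(-z)$ lie in $\cT$, and
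\[
-z\bI(-z)=-z+\bt+\textstyle\sum_\alpha\lb\varphi^\alpha/(-z-\psi)\rb\varphi_\alpha .
\]
\item[(M2)] By \cite{G3}, $\cT$ is a free $\cx[t,z][[s]]$-module with basis $U(z)\varphi_\alpha:=\wh\varphi_\alpha$. We have $(U(-z)a,U(z)b)=(a,b)$, and the kernel
\[
\cV(z,w)=\sum_\alpha\frac{\varphi_\alpha\otimes\varphi^\alpha}{-z-w}+\sum_{\alpha,\alpha'}\Big\langle\!\!\Big\langle\frac{\varphi^\alpha}{-z-\psi},\frac{\varphi^{\alpha'}}{-w-\psi}\Big\rangle\!\!\Big\rangle\varphi_\alpha\otimes\varphi_{\alpha'}
\]
equals $\sum_\alpha U(z)\varphi_\alpha\otimes U(w)\varphi^\alpha/(-z-w)$. The analogous statements hold for twisted theories \cite{CG}.
\end{enumerate}
The \textsf{real correlators} of $W$ are the forms on $\cT$ defined for $\chi+n>0$ by
\[
\cC_{\chi,n}(\wh a_1,\dots,\wh a_n)=\sum_{l\ge0}\frac1{l!}\langle a_1,\dots,a_n,\underbrace{\bt,\dots,\bt}_l\rangle_\chi .
\]

\begin{lemma}\label{L.anc}
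For $a_i\in\cH$, the value $\cC_{\chi,n}(z^{j_1}Ua_1,\dots,z^{j_n}Ua_n)$ lies in $\bA$. It vanishes if $\sum j_i>\frac32\chi+n$.
\end{lemma}

\begin{proof}
The first claim holds by definition. For the second we follow \cite{KM}. Let $\ov\psi_i$ be pulled back from the real Deligne-Mumford space by forgetting the map and the last $l$ pairs. Then $\psi_i-\ov\psi_i$ is represented by the stratum where $y_i^+$ lies on a rational tail which is contracted by this stabilization. The tail and its conjugate are contracted to the distinct points $y_i^\pm$, so they are disjoint. They therefore form a doublet, attached at a conjugate pair of nodes.

By (V2) and Proposition~\ref{P.or}, multiplying an insertion $a$ by $\ov\psi_i$ thus amounts to replacing it by $za-\sum\lb a,\varphi^\alpha\rb\varphi_\alpha$. This is the polynomial part of $z\wh a$. Hence the value in question is the correlator of the insertions $\ov\psi_i^{\,j_i}a_i$. The Deligne-Mumford space has real dimension $3\chi+2n$ and the circle acts trivially on it, which gives the vanishing.
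\end{proof}

\section{Proof of the Splitting Theorem \ref{T.split}}\label{S.split}

We identify $\cH[t^{-1}]$ with the even cohomology of $X\sqcup O$, with the pairing twisted by the inverse Euler class of the normal bundle. All rational functions of $z$ are now expanded at $z=0$.

\smallskip
\textsc{Step 1. (Cutting a fixed map)} Let $f:\Sigma\to W$ be a real map fixed by the circle. A finite cover of the circle acts on $\Sigma$ and commutes with $\sigma$. Call a node \textsf{moving} if its smoothing line $T_{y_1}\otimes T_{y_2}$ has nonzero weight. At a real node, $\sigma$ acts anti-linearly on this line, so the weight equals its negative. Therefore {\em all moving nodes come in conjugate pairs}.

Cut $\Sigma$ at the moving nodes, and call each $\sigma$-orbit of connected components a \textsf{piece}. A piece is of one of two kinds. A \textsf{fixed piece} is a stable real map to $X$ or to $O$. A \textsf{chain piece} consists of chains of covers of orbit closures, with special points only at the ends. Since $\sigma$ reverses the direction of the complexified flow, a chain piece is either a rational doublet with at most two special pairs, or a single chain whose ends are conjugate. In both cases
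\begin{equation}\label{chain}
\chi_v+n_v\le0 .
\end{equation}

\textsc{Step 2. (Splitting its contribution)} The pieces are the vertices of a connected graph, whose edges are the pairs of moving nodes. The corresponding fixed locus is the fiber product, over $X\sqcup O$, of the fixed loci of the pieces, divided by automorphisms. The normalization sequence splits the virtual tangent bundle accordingly. By Proposition~\ref{P.or} this splitting preserves orientations, because $r=2$. The localization contribution is therefore the contraction of the contributions of the pieces with
\begin{equation}\label{node}
\sum\frac{\varphi_\alpha\otimes\varphi^\alpha}{-\psi_1-\psi_2}
\end{equation}
along each edge. For the moment the sum includes the odd classes.

There is no further numerical factor. The choice of $y^+$ in a pair of nodes gives $\frac12$, the two new marked pairs give $4$ through the factor $2^{-n}$, and the change in $\chi$ gives $\frac12$ through $2^{-\chi/2}$. Subgraphs which are trees of rational doublets contribute as in the complex genus zero theory, restricted to $\iota$-invariant arguments. Indeed, $\bt$, the complex correlators and \eqref{node} are all $\iota$-invariant.

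\smallskip
\textsc{Step 3. (Resummation)} Consider a marked point with insertion $\varphi^\alpha/(-z-\psi)$. On a chain piece $\psi$ is invertible, so the contribution is a power series in $z$. On a fixed piece $\psi$ is nilpotent, so the contribution has only negative powers of $z$. Let
\[
-z+\bt^\loc,\qquad a^\loc,\qquad J(z,w)
\]
be the parts of $-z\bI(-z)$, of $\wh a$, and of the second sum in $\cV(z,w)$ with no negative powers. They collect the graphs whose distinguished points lie on chain pieces. Define $\vartheta(z)$ in the same way from the real one-point function with $\chi=-1$. By \eqref{node}, substituting the $\psi$-class of a fixed piece for $z$ in these series attaches the graphs to that piece.

Use the twisted theories of $X$ and of $O$ at the point $\bt^\loc$ to define a hat operation, a kernel $\cV^\loc$, modules $\cT_X$ and $\cT_O$, and real correlators $\cC^X$ and $\cC^O$, exactly as for $W$. Here the inputs may be power series in $z$. Modulo any power of $s$, the correlators vanish on high powers of $z$, so all the sums below converge $s$-adically.

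Summing the graphs whose distinguished point lies on a fixed piece shows that the expansion of $\wh a$ is the hat of $a^\loc$. Thus $\cT\subset\cT_X\oplus\cT_O$. Since $U\equiv1\bmod s$, the $U\varphi_\alpha$ form a $\La[[z]]$-basis of $\cT_X\oplus\cT_O$, and $\cC$ extends to this module by Lemma~\ref{L.anc}. Let $\Xi$ be the hat of $\vartheta$, and let $\Pi$ be the hat of $J$ in both variables.

Now take a graph contributing to $\cC_{\chi,n}$. Remove the trees of rational doublets which are attached by one edge and carry only insertions $\bt$. Call a remaining vertex stable if $\chi_v+n_v>0$, where $n_v$ counts its remaining edges and those of the $n$ legs that it carries. There is a stable vertex because $\chi+n>0$, and by \eqref{chain} all stable vertices are fixed pieces. The other vertices have $(\chi_v,n_v)=(-2,2)$ or $(-1,1)$. They form paths of three kinds:
\begin{itemize}
\item from a stable vertex to a leg $a$, contributing $a^\loc-a$;
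\item between stable vertices, contributing $J$;
\item from a stable vertex to a vertex of type $(-1,1)$, contributing $\vartheta$.
\end{itemize}
The removed trees change $\bt$ to $\bt^\loc$ at the stable vertices.

The odd classes of the fixed locus lie in $H^3(X)$, and the stable vertices vanish on them by the dimension count in the proof of Lemma~\ref{L.CX} below. So they can be discarded, and we obtain $\cC=(\cC^X\oplus\cC^O)^{\Pi,\Xi}$.

\smallskip
\textsc{Step 4. (The mixed propagator)} In the graph sum for $\cV$, the graphs with both distinguished points on one fixed piece give $\cV^\loc$, and the others give $\Pi$. Thus $\Pi=\cV-\cV^\loc$, and $\cV^\loc$ has no component joining $X$ to $O$. Let $\mathrm{pr}_X$ be the projection onto the cohomology of $X$. It preserves $\cT_X\oplus\cT_O$, so
\[
\Theta(z)=U(z)^{-1}\,\mathrm{pr}_X\,U(z)
\]
is a power series in $z$. By (M2), the component of $\Pi$ in $\cT_X\otimes\cT_O$ is
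\begin{equation}\label{mixed}
\Pi^{XO}=(U(z)\otimes U(w))\,\frac{\sum_\alpha\Theta(z)\varphi_\alpha\otimes(1-\Theta(w))\varphi^\alpha}{-z-w}.
\end{equation}
In particular this fraction is a power series in $z$ and $w$. \qed

\section{The contribution of the 3-fold}\label{S.X}

In this section we control the poles of $\Theta$ and identify $\cC^X$. Put $s_j=s^{2\kappa_j}$ and
\[
q_0=s_0/t^2,\qquad p=t+2s_2,\qquad q^{1/2}=s^{\kappa_0}/p,\qquad \ep=H/z .
\]
This embeds $\cx[[q^{1/2}]]$ in $\La$. We treat $\log q_0$ as a formal symbol, and $\log q=\log q_0-2\log(p/t)$. Let $\bB_l\subset\La$ be the $\bA[t^{-1}]$-span of the $p^{-i}Y^j$ with $0\le i,j\le l$. Then $\bB_l\bB_{l'}\subset\bB_{l+l'}$, and $\bB=\bigcup_l\bB_l$ is a ring containing $R$.

\subsection{The restriction of the $I$-function}
With $\mathsf B_j$ the Bernoulli polynomials, let
\[
\mathsf g(\theta;x)=\exp\sum_{j\ge1}\frac{(-x)^j\,\mathsf B_{j+1}(1+\theta)}{j(j+1)} .
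\]
Its $x^k$-coefficient is a polynomial in $\theta$ of degree at most $2k$. The difference and reflection formulas for $\mathsf B_j$ give
\begin{equation}\label{g1}
\mathsf g(\theta+1;x)=\frac{\mathsf g(\theta;x)}{1+x(\theta+1)},\qquad \mathsf g(\theta;x)\,\mathsf g(-\theta;-x)=\frac1{1+x\theta}.
\end{equation}
Moreover, $\mathsf g(\theta;1/y)$ is the Stirling series of $\sqrt{2\pi}\,y^{\theta+y+1/2}e^{-y}/\Gamma(1+\theta+y)$. So for $j\in\Z$,
\[
\mathsf g(\theta+j;\tfrac1y)=\mathsf g(\theta;\tfrac1{y+j})\;e^j\,(1+\tfrac jy)^{-\theta-y-j-1/2}
\]
as formal series in $1/y$. Multiplying this by the same identity for $(-y,-j)$ shows that the series
\[
\Upsilon(\theta_+,\theta_-;t)=t^{-\theta_+-\theta_--1}\,\mathsf g(\theta_+;z/t)\,\mathsf g(\theta_-;-z/t)
\]
satisfies
\begin{equation}\label{g2}
\Upsilon(\theta_++j,\theta_--j;t)=e^{jz\partial_t}\,\Upsilon(\theta_+,\theta_-;t).
\end{equation}
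Put $\mathsf G(z)=\mathsf g(\ep;z/t)\,\mathsf g(\ep;-z/t)$.

\begin{prop}\label{P.I}
For each monomial $\fm$,
\begin{equation}\label{IX}
t^{-1}q_0^\ep\,\mathsf G(z)\,\bI_\fm(z)|_X=\sum_{k\ge0}z^k\,\cD_k\,I(q;\ep),
\end{equation}
where $\cD_k$ is a polynomial in $D$ of degree at most $2k$ with coefficients in $p^{-2k-1}\bA$. The leading term is $p^{-1}I$ for $\fm=1$ and $zp^{-1}DI$ for $\fm=H$.
\end{prop}

\begin{proof}
Write $d=H\cdot\beta$, $a_\pm=w_\pm\cdot\beta$, $b_\pm=v_\pm\cdot\beta$ and $a=a_++a_-$. On $X$ we have $v_\pm=w_\pm=0$, so only the classes with $d,a_\pm,b_\pm\ge0$ contribute. The divisors $w_\pm$ and $v_\pm$ give the factors $1/(a_\pm!\,z^{a_\pm})$ and $1/(b_\pm!\,z^{b_\pm})$.

By \eqref{div}, $u_\pm$ restricts to $H\pm t$ and has degree $n_\pm=d+a_\pm\pm(b_+-b_-)$. By \eqref{g1} its factor is
\[
(\pm t)^{-n_\pm}\,\mathsf g(\ep+n_\pm;\pm z/t)\big/\mathsf g(\ep;\pm z/t).
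\]
The sign $(-1)^{n_-}$ combines with that in \eqref{Nov} to give $(-1)^{a_-+b_-}$. By \eqref{g2} with $j=b_+-b_-$, the sum over $b_\pm$ acts on the terms with $b_\pm=0$ as the operator
\begin{equation}\label{shift}
\exp\Big(\frac{s_2}{z}(e^{z\partial_t}-e^{-z\partial_t})\Big)=e^{2s_2\partial_t}\exp\Big(2s_2\sum_{l\ge1}\frac{z^{2l}\partial_t^{2l+1}}{(2l+1)!}\Big).
\end{equation}
For $\fm=1$, the terms of the left side of \eqref{IX} with $b_\pm=0$ sum to
\[
\frac1t\sum_{a_\pm}\frac{(-1)^{a_-}}{a_+!\,a_-!}\Big(\frac{zs_1}t\Big)^{a}\prod_i\prod_{j=1}^{k_ia}((2k_i+1)D+j)\;\mathsf g(D+a_+;\tfrac zt)\,\mathsf g(D+a_-;-\tfrac zt)\,I(q_0;\ep).
\]
Here we used $\sum k_i=2$, so that the equations of $W$ supply $2a$ extra powers of $z$. The coefficient of $z^k$ has degree at most $2k$ in $D$ and a pole of order at most $k+1$ in $t$.

On functions of $q_0$ we have $\partial_t=-2D/t$, so $\partial_t$ raises both the degree and the pole order by at most one. Since $2l+1\le4l$, the second factor in \eqref{shift} respects the stated bounds. The first factor replaces $t$ by $p$ and $q_0$ by $q$.

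For general $\fm$, a factor $H$ inserts $zD$ and a factor $w_\pm$ inserts $za_\pm$. A power of $v_\pm$ inserts a power of $zb_\pm$, which multiplies \eqref{shift} by a polynomial in $z$ and $s_2e^{\pm z\partial_t}$. All of these respect the bounds.
\end{proof}

\begin{cor}\label{C.Theta}
The coefficient of $z^j$ in $\Theta(z)$ has matrix entries in $\bB_{2j+8}$.
\end{cor}

\begin{proof}
Choose monomials $\fm$ which form a $\cx[t]$-basis of the equivariant cohomology of $V$. Since $\bI_\fm\equiv\fm\bmod s$, every class $a$ on $V$ is the polynomial part of a combination of the $\bI_\fm(-z)$ with coefficients in $\cx[t,z][[s]]\subset\bA[[z]]$. By (M1) this combination is $Ua$. In particular $U$ preserves the ambient classes. By (M2) it also preserves their orthogonal complement, on which $\Theta$ therefore vanishes by Lemma~\ref{L.W}.

Decomposing the $\varphi_\alpha$ into ambient and orthogonal parts requires only a fixed power of $t^{-1}$. By (M2),
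\[
(a,\Theta(z)b)=\int_X\frac{U(-z)a\cdot U(z)b}{H^2-t^2}.
\]
So it suffices to bound the pairing of two series $\bI_\fm$. By \eqref{g1}, $(H^2-t^2)^{-1}=-t^{-2}\mathsf G(z)\mathsf G(-z)$. Hence \eqref{IX} and \eqref{pair} give
\[
\int_X\frac{\bI_\fm(-z)\,\bI_{\fm'}(z)}{H^2-t^2}=\sum_{k,k'}(-1)^kz^{k+k'-3}\,\Omega(\cD_kI,\cD'_{k'}I).
\]
Only the terms with $k+k'\le j+3$ affect the coefficient of $z^j$ in $\Theta$. They have a pole of order at most $2j+8$ in $p$, and degree at most $2j+6$ in $Y$ by \eqref{omega}.
\end{proof}

\subsection{The twisted correlators of $X$}
Let $y_0=z\bI(-z)$ and $y_1=\bI_H(-z)$. Both lie in $\cT$.

\begin{lemma}\label{L.CX}
There is a continuous $\La$-linear map $\ell:\cT_X\to\La e_0\oplus\La e'$ such that
\[
\cC^X_{\chi,n}=(p/\ii)^\chi\,\ell^*\cP_{\chi,n},\qquad \ell(y_0|_X)=e_0,\qquad\ell(y_1|_X)=e' .
\]
\end{lemma}

\begin{proof}
The moduli space of real maps to $X$ with $n$ marked pairs has virtual dimension $2n$. Only the $\iota$-invariant part of an insertion contributes. Since $\iota1=-1$ and $H^1(X)=0$, this part has real degree at least two, where $z$ has degree two and $t$ is a scalar. So a nonzero integral involves only the insertions $H$ and $z$, and only the leading power of $t$ in the twisting class. In particular it involves no odd classes.

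By Lemma~\ref{L.orW}, the leading factor for a connected curve of degree $d$ is $t^{\chi-d}$, so its weight is $2^{-\chi/2}t^\chi q_0^{d/2}$. A doublet whose halves have genus $g$ and degree $d$ has weight
\[
2^{-g}(-s_0)^d(-t^2)^{g-1-d}=(t/\ii)^{2g-2}\,2^{-g}q_0^d .
\]
Connected curves of degree zero do not contribute. Indeed, $X^\phi$ is an orientable 3-manifold, hence parallelizable, and $H$ restricts to a torsion class on it. So the integrand and the obstruction bundle are pulled back from the Deligne-Mumford space.

With our normalization, the divisor equation has the factor $d/2$ for a real map of degree $d$, and the dilaton equation has the factor $\chi+n$. The genus one doublets give the exceptional dilaton term $\frac12\cdot\frac{e(X)}{24}$. Thus the twisted potential at the input $(1-\xi^0)z+\xi^1H$ is
\[
(t/\ii)^\chi\,\wh G_\chi(\xi^0,\ \xi^1+\xi^0\log q_0),
\]
up to terms which do not affect the derivatives with $\chi+n>0$.

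For $y\in\cT_X$, let $-\xi^0$ and $\xi^1$ be its coefficients of $z$ and $H$, and set
\[
\ell(y)=\tfrac pt\,(\xi^0,\ \xi^1+\xi^0\log q_0).
\]
The series $\mathsf G-1$ has positive degree in $(H,z)$. So Proposition~\ref{P.I} shows that $\ell$ sends $-z\bI(-z)|_X$ to $(I_0,I_1)$ and $y_1|_X$ to $(DI_0,DI_1)$. The first of these is the base point, and the lemma follows from the homogeneity of \eqref{Ghat}.
\end{proof}

\section{Proof of the Real Feynman Rule \ref{T.main}}\label{S.main}

The next lemma converts control of the poles in $t$ into rationality in $q^{1/2}$.

\begin{lemma}\label{L.rat}
If $f\in\cx[[q^{1/2}]]$ lies in $\bB_l$, then $(1-\mu q)^lf$ is a polynomial in $q^{1/2}$ of degree at most $3l$.
\end{lemma}

\begin{proof}
Note that $\bA=\cx[p][[s]]$ and $\La=\cx[p^{\pm1}][[s]]$. Write $(1-\mu q)^lf=\sum_jh_jq^{j/2}$. Since $1-\mu q\in p^{-2}\bA$, there is an $a\ge0$ such that
\[
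(p-2s^{2\kappa_2})^a\,p^{3l}\sum_jh_j\,s^{\kappa_0j}p^{-j}\ \in\ \cx[p][[s]].
\]
For $b>0$, the coefficient of $p^{-b}$ is
\[
\sum_{i=0}^a\binom ai(-2)^i\,h_{j(i)}\,s^{2\kappa_2i+\kappa_0j(i)}=0,\qquad j(i)=3l+b+a-i.
\]
The powers of $s$ are distinct because $\kappa_0\ne2\kappa_2$. Taking $i=a$ gives $h_{3l+b}=0$.
\end{proof}

\begin{proof}[\bf\em Proof of Theorem \ref{T.main}]
\textsc{Step 1.} Let $\cC'$ be the Feynman transform of $\cC$ with propagator $-\Pi^{XO}-\Pi^{OX}$ and zero terminator. By Theorem~\ref{T.split} and \eqref{group},
\[
\cC'=(\cC^X)^{\Pi^{XX},\Xi^X}\oplus(\cC^O)^{\Pi^{OO},\Xi^O}.
\]
Let $n\ge1$, and take each argument to be $\mathrm{pr}_Xy_0$ or $\mathrm{pr}_Xy_1$. Then only the first summand contributes. By Lemma~\ref{L.CX}, the result is $(p/\ii)^\chi$ times the corresponding value on $e_0,e'$ of
\[
\ff'=\cP^{S^\natural,\De^\natural},\qquad S^\natural=(p/\ii)^{-2}(\ell\otimes\ell)\Pi^{XX},\quad\De^\natural=(p/\ii)^{-1}\ell(\Xi^X).
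\]

\textsc{Step 2.} Now compute the same value from the graph sum defining $\cC'$, in the basis $z^jU\varphi_\alpha$. The $y_i$ have coordinates in $\bA[[z]]$. By Corollary~\ref{C.Theta}, the $z^j$-coefficient of a leg lies in $\bB_{2j+8}$. By \eqref{mixed}, the $z^jw^{j'}$-coefficient of an edge lies in $\bB_{2(j+j')+18}$.

By Lemma~\ref{L.anc}, the vertices lie in $\bA$, and a term vanishes unless its total degree in $z$ is at most $\sum_v(\frac32\chi_v+n_v)\le\frac32(\chi+n)$. So the sum is finite. By \eqref{count} each graph has at most $3(\chi+n)$ half-edges, and the sum lies in $\bB_{30(\chi+n)}$. Therefore $\ff'_{\chi,n}$ takes values in $\bB_{31(\chi+n)}$ on the basis $(e_0,e')$ for all $n\ge1$.

\smallskip
\textsc{Step 3.} By \eqref{group}, $\ff'=\ff^{S',\De'}$ with $S'=S^\natural-S$ and $\De'=\De^\natural-\De$. By Lemma~\ref{L.rigid}, the components of $S'$ and $\De'$ lie in $\bB_{l_0}$ for an absolute constant $l_0$. A connected graph with a leg has no vertex of valence zero. Hence $\ff=(\ff')^{-S',-\De'}$ and \eqref{count} show that $\ff_{\chi,n}$ takes values in $\bB_{(31+3l_0)(\chi+n)}$ for $n\ge1$.

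For $n=0$ we have $\chi f_{\chi,0}=\ff_{\chi,1}(e_0)$ by Lemma~\ref{L.low}(a). So in all cases $f_{\chi,n}\in\bB_{M(\chi+n)}$ with $M=62+6l_0$. By its definition $f_{\chi,n}$ lies in $\cx[[q^{1/2}]]$, and Lemma~\ref{L.rat} completes the proof.
\end{proof}

\begin{proof}[\bf\em Proof of Corollary \ref{C.hae}]
Use $\cP=\ff^{-S,-\De}$ and $e_1=e'+Be_0$. By Theorem~\ref{T.main}, Lemma~\ref{L.low}(a) and $\ff_{0,1}(e_0)=e(X)/48$, the vertices take values in $R$ on $(e_0,e')$. Differentiating the graph sum with respect to $S^{11}$ cuts an edge into two legs $e_1$, and differentiating with respect to $\De^1$ turns a tail into a leg $e_1$. This gives the first two equations.

A graph without legs depends only on the components of $S$ and $\De$ in the basis $(e_0,e')$. These are
\[
S^{11},\quad S^{01}+BS^{11},\quad S^{00}+2BS^{01}+B^2S^{11},\quad\De^1,\quad\De^0+B\De^1,
\]
and the vector field in the third equation annihilates all of them.
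\end{proof}

\begin{rem}
For $(\chi,n)=(1,0)$ every graph has one vertex, by \eqref{count}. Since $P_{-1,2}=-C\De^1$, the two graphs with a loop cancel and the others give \eqref{genus2}.

The following check on the signs plays no role in the proof. For the quintic, substitute $N_{0,1}=15$, $N_{0,3}=2300/3$, $N_{1,2}=0$ and the genus two values $N_{2,1}=-5/8$, $N_{2,3}=-65/2$ predicted by the real Gopakumar-Vafa formula \cite{W2, GI1}. The terms of order $q^{3/2}$ in \eqref{genus2} cancel, leaving $f_{1,0}=-\frac{85\,\ii}{16\sqrt2}\,q^{1/2}+O(q^{5/2})$. This is consistent with the expectation in \cite{E} that $G_1$ has no conifold pole.
\end{rem}

\end{document}
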